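\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\s}{\mathfrak s}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{assumptions}{Standing Assumptions}
\newtheorem*{example}{Example}
\newtheorem*{guess}{False Statement}
\begin{document}
\title[Systems of quadratic forms]{Systems of Quadratic Forms over
Henselian Local Domains.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11E76; Secondary: 11E81, 13J15, 14G05}
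\begin{abstract}
Let $K$ be the quotient field of an $n$-dimensional excellent henselian
local domain whose residue field is algebraically closed of
characteristic $\ne2$. We prove that any $r$ quadratic forms in more
than $2^nr$ variables have a non-trivial common zero in $K$.
This is the quadratic case of the question whether $K$ is a
$C_n$-field. The bound is sharp, and mixed characteristic is allowed.
A variant for finite residue fields shows that the quotient field of
$\Z_p[[x_2,\ldots,x_n]]$ has $u$-invariant $2^{n+1}$ for odd $p$.
\end{abstract}
\maketitle

\section{Introduction}
A field is called $C_n$ if every form of degree $d$ in more than $d^n$
variables has a non-trivial zero. By the theory of Tsen and Lang
(\cite{La}, \cite[Chapter 5]{Pf}), the function field of an
$n$-dimensional variety over an algebraically closed field is $C_n$.
The local counterpart is an old problem.

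\medskip
\begin{em}
Let $R$ be an excellent henselian local domain of dimension $n$ with
algebraically closed residue field, for instance
$\C[[x_1,\ldots,x_n]]$. Is its quotient field $K$ a $C_n$-field?
\end{em}

\medskip
By a theorem of Lang and Nagata, the property $C_n$ is equivalent to
its version for systems of $r$ forms of degree $d$ in more than $d^nr$
variables. In degree two the problem therefore reads:

\medskip
\begin{em}
Do $r$ quadratic forms over $K$ in more than $2^nr$ variables always
have a non-trivial common zero?
\end{em}

\medskip
For $n=1$ the answer is yes, by Lang \cite{La} and Greenberg \cite{G2}.
Their argument divides approximate solutions by a power of a
uniformizer, and no such step is available for $n\ge2$.
The published results known to us for $n\ge2$ concern a single form,
that is, the largest dimension $u(K)$ of an anisotropic quadratic form.
Choi, Dai, Lam and Reznick \cite{CDLR} proved $u(\C((x,y)))=4$ and asked
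about more variables. Two-dimensional henselian domains were treated by
Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{COP}, and Hu
\cite{Hu2} obtained $u(\C((x,y,z)))=8$. For systems, such results give
only bounds quadratic in $r$ (see \cite{Le1}).
In arbitrary dimension, the related problem on sums of squares was
solved by Benoist \cite{Be}.

We answer the second question for all $n$ and $r$ when the residue
characteristic is not $2$. Forms of higher degree are not treated here.

\begin{theorem}\label{thm1}
Let $R$ be an excellent henselian local domain of dimension $n$ with
quotient field $K$. Assume that the residue field is algebraically
closed of characteristic $\ne2$.

Then any $r$ quadratic forms over $K$ in more than $2^nr$ variables
have a non-trivial common zero in $K$.
\end{theorem}

For a finite residue field one expects one more factor $2$.
Heath-Brown \cite{HB} proved that $r$ quadratic forms in more than $4r$
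variables over a $p$-adic field have a common zero if the residue field
is large. Leep \cite{Le2} deduced the sharp bound for the $u$-invariant
of function fields over $p$-adic fields. For curves this bound was
found by Parimala and Suresh \cite{PS}. For two-dimensional henselian
domains see \cite{Hu1}. The next two results extend this to every
dimension.

\begin{theorem}\label{thm2}
Let $R$ be an excellent henselian local domain of dimension $n$ with
quotient field $K$ and with finite residue field of odd characteristic.
Let $l$ be a prime.

Then any $r$ quadratic forms over $K$ in more than $2^{n+1}r$ variables
have a non-trivial common zero in a cyclic extension of $K$ of
$l$-power degree.
\end{theorem}

\begin{corollary}\label{cor}
Let $F/K$ be a field extension of transcendence degree $m$.
\begin{enumerate}
\item
For $K$ as in theorem~\ref{thm1}, any $r$ quadratic forms over $F$ in
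more than $2^{n+m}r$ variables have a non-trivial common zero in $F$.
\item
For $K$ as in theorem~\ref{thm2}, we have $u(F)\le2^{n+m+1}$.
\end{enumerate}
\end{corollary}

Both theorems rest on a statement of commutative algebra. It carries
the $p$-adic minimization of Birch and Lewis \cite{BL} over to rings of
any dimension. For a symmetric bilinear map $B$ and a submodule $A$ of
its source, let $A^2$ be the module generated by $B(A,A)$. We write
$\ell$ for length.

\begin{theorem}\label{thm3}
Let $R$ be an excellent regular domain of finite dimension, let
$B:R^M\times R^M\to R^r$ be symmetric and bilinear, and let
$\theta>r/M$.

Then there is a submodule $0\ne\La\subset R^M$ such that
\[
\ell(\La_\p^2/A^2)\le 2^{\hgt\p}\,\theta\,\ell(\La_\p/A)
\]
for every prime $\p$ and every submodule $A\subset\La_\p$ of finite
colength.
\end{theorem}

The module $\La$ is constructed by induction on the height. The main
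points are that in each height only finitely many primes need a
correction, and that at each of them the correction terminates.
To pass from $\La$ to a zero we use Gauss sums together with a tangent
space bound for the forms of given rank in a linear system. This idea
is taken from \cite{HB}, where it is traced back to Davenport.
It gives theorem~\ref{thm2} directly. For theorem~\ref{thm1} a further
factor $2$ has to be saved.

\section{Preparations}
All rings are noetherian. A ring homomorphism is \emph{regular} if it is
flat with geometrically regular fibers. We use two theorems on this
notion.
\begin{enumerate}
\item[(P)] (Popescu \cite{Po}.)
If $R\to S$ is regular, then $S$ is a filtered colimit of smooth
$R$-algebras. As a consequence, if $R$ is excellent henselian local,
every solution in $\hat R$ of a system of polynomial equations over $R$
is a limit of solutions in $R$.
\item[(A)] (Andr\'e \cite{An}.)
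A flat local homomorphism with excellent source and geometrically
regular closed fiber is regular.
\end{enumerate}

\subsection{Pairings}
A \emph{pairing} over $R$ is a symmetric bilinear map
$B:\La\times\La\to N$ of finitely generated $R$-modules whose image
generates $N$. We denote it simply by $\La$, and its base change to an
$R$-algebra $S$ by $\La_S$. For submodules $A,A'\subset\La$ let $AA'$ be
the submodule of $N$ generated by $B(A,A')$. Every submodule $A$ is
itself a pairing, with values in $A^2$.

Let $(R,\m)$ be local. We write $c(D)$ for the colength of a submodule
$D$ of $\La$ or of $N$, and call $D$ \emph{cofinite} if $c(D)<\infty$.
If $c(A)\le b$, then $A\supset\m^b\La$ and $A^2\supset\m^{2b}N$.
A \emph{chain} is a sequence $A_0\subset A_1\subset\ldots$ of cofinite
submodules with $A_i=\La$ for large $i$.

\begin{definition}
A pairing over a local ring is \emph{$\theta$-tight} if
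$c(A^2)\le\theta\,c(A)$ for all cofinite $A\subset\La$.
It is \emph{$\theta$-stable} if every chain satisfies
\[
\sum_{m\ge0}c\Bigl(\sum_{i+j=m}A_iA_j\Bigr)\le\theta\sum_{i\ge0}c(A_i).
\]
It is \emph{$\theta$-good} if $\La_\q$ is $2^{\hgt\q+1}\theta$-stable for
every non-maximal prime $\q$.
\end{definition}

Tightness depends only on the completion of $R$ and passes to
quotients of $R$.

\begin{lemma}\label{double}
A $\theta$-tight pairing is $2\theta$-stable.
\end{lemma}
\begin{proof}
The terms with $m=2i$ and $m=2i+1$ are both at most $c(A_i^2)$.
\end{proof}

Fix $t\in\m$. Let $E$ be $\La$ or $N$, and let $D\subset E$ be a
submodule with $c(D+tE)<\infty$. The \emph{layers} of $D$ are the numbers
\[
\lambda_i(D)=c\bigl((D:t^i)+tE\bigr)=c(D+t^{i+1}E)-c(D+t^iE).
\]
They do not increase with $i$, and their sum is $c(D)$. If $E/D$ has no
$t$-torsion, they are all equal. By the associativity formula for
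multiplicities, their eventual value is
\begin{equation}\label{mult}
\mu(D)=\sum_\q c(D_\q)\,\ell\bigl(R/(\q,t)\bigr),
\end{equation}
where $\q$ runs over the primes with $\dim R/\q=1$ and $t\notin\q$.

\begin{lemma}\label{special}
Let $\q$ be a prime such that $R/\q$ is a discrete valuation ring with
uniformizer $t$. If $\La_{R/t}$ is $\theta$-tight (resp.\
$\theta$-stable), then so is $\La_\q$.
\end{lemma}
\begin{proof}
For cofinite $A\subset\La_\q$ let $\tilde A$ be its preimage in $\La$.
The module $\La/\tilde A$ is killed by a power of $\q$ and has no
$t$-torsion, so $\lambda_0(\tilde A)=c(A)$ by \eqref{mult}. If $N/D$ is
killed by a power of $\q$, then $c(D_\q)=\mu(D)\le\lambda_0(D)$.
Apply this to $D=\tilde A^2$, resp.\ to
$D=\sum_{i+j=m}\tilde A_i\tilde A_j$, and note that $\lambda_0$ is the
colength modulo $t$.
\end{proof}

\subsection{Change of rings}
\begin{lemma}\label{poly}
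Let $\n$ be a prime of $R[y]$ over $\m$, and let $S=R[y]_\n$.
\begin{enumerate}
\item If $\n=\m R[y]$ and $\La$ is $\theta$-stable, then $\La_S$ is
$\theta$-stable.
\item If $\n$ is maximal and $\La$ is $\theta$-stable, then $\La_S$ is
$\theta$-tight.
\item If $\n=(\m,y)$ and $\La_S$ is $\theta$-tight, then $\La$ is
$\theta$-stable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply lemma~\ref{special} to $R[y]_{(\m,y)}$ with $t=y$.

(2) Let $A\subset\La_S$ be cofinite, with preimage $D\subset\La[y]$.
The lengths of $\La[y]/D$ and $N[y]/D^2$ over $R$ are $f\,c(A)$ and
$f\,c(A^2)$, where $f$ is the residue degree of $\n$.
Let $D_i\subset\La$ consist of the coefficients of $y^i$ in the elements
of $D$ of degree $\le i$. Filtering by the degree, we get
$\ell_R(\La[y]/D)=\sum_ic(D_i)$. In particular $(D_i)$ is a chain.
The same formula holds for $D^2$, and
$(D^2)_m\supset\sum_{i+j=m}D_iD_j$. The assertion follows.

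(3) Given a chain $(A_i)$, apply tightness to $\bigoplus_iA_iy^i$.
\end{proof}

\begin{lemma}\label{regular}
Let $R\to S$ be a regular local homomorphism of regular local rings, and
let $d=\dim S-\dim R$. Assume that $\La$ is $\theta$-stable.

Then $\La_S$ is $2^d\theta$-stable. If $d\ge1$, it is
$2^{d-1}\theta$-tight.
\end{lemma}
\begin{proof}
By lemma~\ref{poly}(3), the first assertion follows from the second one
for $S[y]_{(\m_S,y)}$. So let $d\ge1$.

\emph{Step 1.} Suppose that $S$ is a localization of a smooth
$R$-algebra. Then it is a localization of an \'etale
$R[y_1,\ldots,y_m]$-algebra. We number the variables so that
$y_1,\ldots,y_{m-d}$ give a transcendence basis of the residue field $L$
of $S$ over $R/\m$. Let $P$ be the localization of
$R[y_1,\ldots,y_{m-1}]$ at the prime below $\m_S$, and let $L_0$ be its
residue field. By lemmas \ref{double} and \ref{poly}, $\La_P$ is
$2^{d-1}\theta$-stable.

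The field $L$ is finite over $L_0$ and separable over $L_0(y_m)$, so
$L/L_0$ has a primitive element. Let $y\in S$ lift it. We may assume that
$dy$ generates the free rank one module $\Omega_{S/P}$. This is
automatic if $L/L_0$ is inseparable. Otherwise it holds for $y$ or for
$y+\varpi$, where $\varpi$ lifts a uniformizer of $S/\m_PS$.
Now $S$ is essentially \'etale, with trivial residue extension, over the
localization of $P[y]$ at a maximal ideal. The two rings have the same
completion, and lemma~\ref{poly}(2) applies.

\emph{Step 2.} In general, (P) gives $S=\varinjlim S_\iota$, with local
transition maps, where the $S_\iota$ are localizations of smooth
$R$-algebras. Let $x=(x_1,\ldots,x_h)$ be a regular system of parameters
of $S$ which extends one of $R$. We may assume that it comes from all
$S_\iota$. There it is part of a regular system of parameters. So it
generates a prime $\s\subset S_\iota$ of height $h$ over $\m$.

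An extension of $S/(x)$ by a module $E'$ has the form
\[
(E'\oplus S)/\langle(e_i,-x_i):1\le i\le h\rangle,\qquad
e_i\in E',\quad x_ie_j=x_je_i .
\]
Conversely, this formula defines an extension over every ring in which
$x$ is a regular sequence, and it commutes with base change. By
induction, an $S$-module of length $a$ comes, for all large $\iota$,
from a successive extension of $a$ copies of $S_\iota/\s$.

Now let $A\subset\La_S$ be cofinite. Its generators come from a
submodule $A_\iota\subset\La_{S_\iota}$. Finitely presented modules
which become isomorphic over $S$ are isomorphic at a finite stage.
Hence for large $\iota$ the localization $A'$ of $A_\iota$ at $\s$
satisfies $c(A')=c(A)$ and $c(A'^2)=c(A^2)$. We conclude by step 1 for
$(S_\iota)_\s$.
\end{proof}

For $d=0$ tightness can be lost: the form $x^2+y^2$ is $\frac12$-tight
over $\mathbb R$, but not over $\C$. The following case will suffice.

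\begin{lemma}\label{equal}
Let $R$ be a complete regular local ring with algebraically closed
residue field, and let $R\to S$ be a regular local homomorphism. Let
$\q\subset S$ be a prime over $\p\subset R$ with $\hgt\q=\hgt\p$.

If $\La_\p$ is $\theta$-tight, then so is $\La_{S_\q}$.
\end{lemma}
\begin{proof}
Write $S$ as a colimit of smooth $R$-algebras, localize at the primes
below $\q$, and argue as in step 2. This reduces the claim to $T_\s$,
where $T$ is one of these algebras and $\s$ is a prime over $\p$, of the
same height, which is contained in the preimage of $\m_S$.
The completion of $T$ at a maximal ideal containing this preimage is
$R[[z_1,\ldots,z_d]]$. A minimal prime of $\s R[[z]]$ has height
$\hgt\p$, so it equals $\p[[z]]$. The map $T_\s\to R[[z]]_{\p[[z]]}$ is
flat and both maximal ideals are generated by $\p$, so it preserves
lengths. Finally, tightness over $R[[z]]_{\p[[z]]}$ follows from
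lemma~\ref{special}, applied successively to
$R[[z_1,\ldots,z_i]]_{(\p,z_i)}$ with $t=z_i$.
\end{proof}

\subsection{Cataproducts}
We recall a construction from \cite{Sch}. Fix a non-principal
ultrafilter on $\mathbb N$. The words ``almost all'' and ``$\lim$''
refer to it. Let $R$ be a ring and let $(R_\nu,\m_\nu)$ be a sequence of
$R$-algebras which are regular local rings of dimension $h$.
Their \emph{cataproduct} $C$ is the inverse limit over $j$ of the
ultraproducts of the rings $R_\nu/\m_\nu^j$. Its graded ring is a
polynomial ring in $h$ variables, so $C$ is a complete regular local
ring of dimension $h$.

Let $E$ be a finitely generated $R$-module. A sequence of submodules
$D_\nu\subset E_{R_\nu}$ has a \emph{limit} $\bar D\subset E_C$. It is
characterized by the property that $E_C/(\bar D+\m_C^jE_C)$ is the
ultraproduct of the modules $E_{R_\nu}/(D_\nu+\m_\nu^jE_{R_\nu})$ for
every $j$. Modulo $\m_\nu^j$ all lengths are bounded. Hence limits
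commute with finite sums, with multiplication by ring elements, and
with the product given by a pairing over $R$. Moreover
\begin{equation}\label{lim}
c(\bar D)=\lim c(D_\nu)\in\mathbb N\cup\{\infty\}.
\end{equation}
Indeed, by Nakayama's lemma a colength is $\le b$ if and only if it is
$\le b$ modulo $\m^{b+1}$, and then the two numbers agree.

\begin{lemma}\label{primes}
Let $R$ be an excellent regular domain, let $\p_\nu$ be primes of height
$h$, and let $C$ be the cataproduct of the rings $R_{\p_\nu}$. Let $\p$
be the prime of all elements which lie in almost all $\p_\nu$.

Then $R_\p\to C$ is a regular local homomorphism.
\end{lemma}
\begin{proof}
The preimage of $\m_C$ is $\p$. As $\p$ is finitely generated, it lies in
almost all $\p_\nu$. Let $L$ be a finite purely inseparable extension of
$\kappa(\p)$, and let $T\subset L$ be a finite $R/\p$-algebra with
quotient field $L$. By excellence $T_f$ is regular for some
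$f\in R\setminus\p$. So for almost all $\nu$ the ring $T_{\p_\nu}$ is
regular local of dimension $h-\hgt\p$. The ideals $\p_\nu T_{\p_\nu}$
have bounded colength. Therefore the cataproduct of these rings is
$T\otimes_RC=L\otimes_{\kappa(\p)}C/\p C$.
Thus $C/\p C$ is geometrically regular of dimension $h-\hgt\p$.
Since $R_\p$ and $C$ are regular, this value of the dimension implies
flatness. Now apply (A).
\end{proof}

Let $R$ be regular local with regular parameters $x_1,\ldots,x_h$, where
$h\ge1$. We write $R(s)$ for the localization of $R[s_1,\ldots,s_h]$ at
$\m R[s]$, and we call $t=\sum s_ix_i$ the \emph{generic parameter}.
The extension $R\to R(s)$ preserves lengths.

\begin{lemma}\label{slice}
Let $C$ and $C'$ be the cataproducts of $(R_\nu)$ and $(R_\nu(s))$, and
let $t\in C'$ be the limit of the generic parameters $t_\nu$.

Then $C\to C'$ is regular. If $\La_C$ is $\theta$-good, then so are
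$\La_{C'}$ and $\La_{C'/t}$.
\end{lemma}
\begin{proof}
Let $k\subset k'$ be the residue fields of $C$ and $C'$. This extension
is an ultraproduct of separable extensions, hence separable. The
derivations $\partial/\partial s_i$ act on $k'$ and kill $k$. It follows
that the map $\Omega_{k(s)}\otimes k'\to\Omega_{k'}$ of absolute
differentials is injective, so $k'/k(s)$ is separable. The map
$C(s)\to C'$ sends regular parameters to regular parameters, so it is
flat with closed fiber $k'$. By (A) it is regular.

A non-maximal prime $\q'$ of $C'$ lies over a non-maximal prime $\q$ of
$C$, and $C_\q\to C'_{\q'}$ is regular. One of the parameters $x_i$ is a
unit in $C_\q$, so $C_\q[s]/(t)$ is a polynomial ring over $C_\q$. Hence
$C_\q\to(C'/t)_{\q'}$ is regular as well when $t\in\q'$.
Now use lemma~\ref{regular}.
\end{proof}

\subsection{Submodules of large colength}
The next result says that large colengths are governed by the
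non-maximal primes.

\begin{proposition}\label{large}
Let $\La$ be a pairing over $R$, and let $R_\nu$ be $R$-algebras which
are regular local rings of dimension $h$, with cataproduct $C$. Assume
that $\La_C$ is $\theta$-good, and let $\theta'>2^h\theta$.

Then there is a number $b$ such that, for almost all $\nu$, every
cofinite $A\subset\La_{R_\nu}$ with $c(A)>b$ satisfies
$c(A^2)\le\theta'c(A)$.
\end{proposition}
\begin{proof}
We use induction on $h$. For $h=0$ the colengths are bounded and there is
nothing to prove. Let $h\ge1$. If the assertion fails, a diagonal choice
gives cofinite submodules $A_\nu$ with $\lim c(A_\nu)=\infty$ and
$c(A_\nu^2)>\theta'c(A_\nu)$ for almost all $\nu$.

We replace $R_\nu$ by $R_\nu(s)$ and take layers with respect to the
generic parameters. By lemma~\ref{slice}, $\La_C$ and $\La_{C/t}$ are
$\theta$-good, and $C/t$ is the cataproduct of the rings
$R_\nu/t_\nu$. Choose $\theta''$ with $2^h\theta<\theta''<\theta'$. Let
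$b$ be the number which the induction hypothesis gives for these rings
and $\theta''/2$. From now on we drop the index $\nu$.

\emph{Thick layers.} Let $a$ be the first index with
$\lambda_a(A)\le b$, and put $A'=(A:t^a)$. We have
$(A^2:t^{2i})\supset(A:t^i)^2$. Hence for $i<a$
\[
\lambda_{2i+1}(A^2)\le\lambda_{2i}(A^2)\le
\lambda_0\bigl((A:t^i)^2\bigr)\le\tfrac12\theta''\lambda_i(A).
\]
This gives
\[
c(A^2)\le\theta''\bigl(c(A)-c(A')\bigr)+c(A'^2).
\]
As $\lambda_0(A')\le b$, a contradiction results from the following
claim.

\emph{Thin layers.} For any sequence of cofinite submodules $A$ with
$\lambda_0(A)\le b$ there is a constant $\gamma$ such that
$c(A^2)\le2^h\theta\,c(A)+\gamma$ for almost all $\nu$.

For $0\le\alpha\le b$ let $D_\alpha=(A:t^i)$, where $i$ is the first
index with $\lambda_i(A)\le\alpha$. Then
$A=D_b\subset\ldots\subset D_0=\La$. By \eqref{lim} the limits satisfy
$\mu(\bar D_\alpha)\le\lambda_0(\bar D_\alpha)\le\alpha$.
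For a non-empty set $\Pi\subset\{0,\ldots,b\}^2$ put
\[
N_\Pi=\sum_{(\alpha,\beta)\in\Pi}D_\alpha D_\beta .
\]
Choose $j$ so that $\lambda_j(\bar N_\Pi)=\mu(\bar N_\Pi)$ for each of
the finitely many $\Pi$. By \eqref{lim}, for almost all $\nu$ we have
\begin{equation}\label{layer}
\lambda_j(N_\Pi)=\mu(\bar N_\Pi)\quad\text{for all }\Pi.
\end{equation}
Fix such a $\nu$. Put $\alpha(i)=\lambda_i(A)$ and
$\Pi(m)=\{(\alpha(i),\alpha(i')):i+i'=m\}$.
Since $t^iD_{\alpha(i)}\subset A$, we have $t^mN_{\Pi(m)}\subset A^2$,
and so
\[
\lambda_{m+j}(A^2)\le\lambda_j(N_{\Pi(m)})=\mu(\bar N_{\Pi(m)}).
\]
At each prime of $C$ of height $h-1$ the modules $\bar D_{\alpha(i)}$
form a chain, and the pairing is $2^h\theta$-stable there. Adding these
inequalities with the weights in \eqref{mult}, we obtain
\[
\sum_m\mu(\bar N_{\Pi(m)})\le2^h\theta\sum_i\mu(\bar D_{\alpha(i)})
\le2^h\theta\sum_i\alpha(i)=2^h\theta\,c(A).
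\]
Each of the first $j$ layers of $A^2$ is at most $c(\m^{2b}N)$, which is
bounded independently of $\nu$. This proves the claim.
\end{proof}

For theorem~\ref{thm1} we need a second inequality, with half the
constant. For a perfect field $k$ let $\OO$ be either $k[[\pi]]$ or, in
characteristic $p$, the ring of Witt vectors $W(k)$ with $\pi=p$.

\begin{assumptions}
The field $k$ is algebraically closed of characteristic $\ne2$, and
$R=\OO[[x_2,\ldots,x_n]]$ with $n\ge1$. We are given a pairing $\La$ over
$R$ such that $\La_\p$ is $2^{\hgt\p}\theta$-tight for every prime $\p$,
and a number $\vartheta>2^{n-1}\theta$.
\end{assumptions}

Let $t\in R(s)$ be the generic parameter. For $A\subset\La_{R(s)}$ put
\[
A^\sharp=\sum_{i\ge0}t^i\,(A:t^i)^2 .
\]

\begin{proposition}\label{sharp}
Under the standing assumptions there is a constant $\gamma$ such that
$c(A^\sharp)\le\vartheta\,c(A)+\gamma$ for all cofinite
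$A\subset\La_{R(s)}$.
\end{proposition}
\begin{proof}
Let $C$ and $C'$ be the cataproducts of the constant sequences $R$ and
$R(s)$. By lemmas \ref{primes} and \ref{slice} they are regular over
$R$. By lemmas \ref{double} and \ref{regular}, $\La_C$ is $\theta$-good.
Hence so is $\La_{C'/t}$. Apply proposition~\ref{large} to the constant
sequence $R(s)/t$. It gives a number $b$ such that
\[
\lambda_i(A^\sharp)\le\lambda_0\bigl((A:t^i)^2\bigr)
\le\vartheta\lambda_i(A)\quad\text{whenever }\lambda_i(A)>b.
\]
Since $(A^\sharp:t^a)\supset(A:t^a)^\sharp$, it remains to treat
submodules with $\lambda_0(A)\le b$.

Suppose that $c(A^\sharp)-\vartheta c(A)$ tends to infinity along a
sequence of such submodules. Define $D_\alpha$, $j$ and $\alpha(i)$ as in
the previous proof, with limits taken over $C'$. At every prime $\q$ of
$C'$ of height $n-1$ the pairing is $2^{n-1}\theta$-tight. This follows
from lemma~\ref{equal} if $\q\cap R$ has height $n-1$, and from lemmas
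\ref{double} and \ref{regular} otherwise. So \eqref{mult} gives
$\mu(\bar D_\alpha^2)\le\vartheta\alpha$. As
$t^iD_{\alpha(i)}^2\subset A^\sharp$, equation \eqref{layer} yields, for
almost all $\nu$ and all $i$,
\[
\lambda_{i+j}(A^\sharp)\le\lambda_j(D_{\alpha(i)}^2)
=\mu(\bar D_{\alpha(i)}^2)\le\vartheta\lambda_i(A).
\]
Hence $c(A^\sharp)\le\vartheta c(A)+j\,c(\m^{2b}N)$, a contradiction.
\end{proof}

\subsection{Counting zeros}
Let $k$ be algebraically closed. An $\OO$-module $G$ of finite length is
a sum of modules $\OO/\pi^{e_i}$. Power series coefficients, resp.\ Witt
coordinates, identify $G$ with an affine space of dimension $\ell(G)$
over $k$ (see \cite{G1}). Multilinear maps become morphisms. Dimensions
of subsets of $G$ refer to this structure. We write $[a]\in\OO$ for the
constant, resp.\ the Teichm\"uller representative, given by $a\in k$.

\begin{lemma}\label{tangent}
Let $G,G'$ be $\OO$-modules of finite length, and let
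$\Phi(z)=\Phi_1(z)+\Phi_2(z,z)$, where $\Phi_1:G\to G'$ is linear and
$\Phi_2$ is bilinear. Then $\dim_0\Phi^{-1}(0)\le\ell(\ker\Phi_1)$.
\end{lemma}
\begin{proof}
Consider the family of varieties
$\{z:\Phi_1(z)+[a]\Phi_2(z,z)=0\}$ with $a\in k$. For $a\ne0$,
multiplication by $[a]$ identifies the fiber with $\Phi^{-1}(0)$. The
fiber over $0$ is $\ker\Phi_1$. The local dimension of the fibers is
upper semicontinuous along the zero section.
\end{proof}

Let $U,W$ be finitely generated $\OO/\pi^e$-modules, and let
$B:U\times U\to W$ be symmetric and bilinear. Put
\[
X(U)=\{x\in U:B(x,x)=0\},\qquad W^\vee=\mathrm{Hom}(W,\OO/\pi^e).
\]
For $\psi\in W^\vee$ let $\rk_U\psi$ be the colength in $U$ of the kernel
of the bilinear form $\psi\circ B$.

These definitions also make sense for $k=\F_q$ with $q$ odd. In that
case let $\chi$ be a character of $\OO/\pi^e$ which is non-trivial on
$\pi^{e-1}\OO$. Then
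\begin{equation}\label{gauss}
\begin{gathered}
\#X(U)=q^{-\ell(W)}\sum_{\psi\in W^\vee}\ \sum_{x\in U}
\chi\bigl(\psi B(x,x)\bigr),\\
\Bigl|\sum_{x\in U}\chi\bigl(\psi B(x,x)\bigr)\Bigr|
\le q^{\ell(U)-\frac12\rk_U\psi}.
\end{gathered}
\end{equation}
The equality is orthogonality of characters. The bound follows by
squaring the absolute value and summing first over pairs with a fixed
difference.

\begin{lemma}\label{dim}
If $k$ is algebraically closed of characteristic $\ne2$, then
\[
\dim X(U)\le\ell(U)-\ell(W)+
\max_\rho\Bigl(\dim\{\psi:\rk_U\psi=\rho\}-\frac\rho2\Bigr).
\]
\end{lemma}
\begin{proof}
For fixed isomorphism types of $U$ and $W$, the assertion for all $B$ is
a first order statement about $k$. By the Lefschetz principle we may
assume $k=\bar\F_p$ with $p$ odd. Then $B$ is defined over a finite
field. The claim follows from \eqref{gauss} over its large extensions and
from the Lang--Weil estimates \cite{LW}.
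\end{proof}

\begin{proposition}\label{ranks}
Under the standing assumptions let $V=\La/\m^e\La$ and $W=N/\m^eN$, and
let $\gamma$ be as in proposition~\ref{sharp}. Then for all $e$ and
$\rho$
\[
\dim\{\psi\in W^\vee:\rk_V\psi=\rho\}\le\vartheta\rho+\gamma .
\]
\end{proposition}
\begin{proof}
Let $Y$ be an irreducible locally closed subset of this constructible
set. Let $k'$ be an algebraic closure of $k(s)$, and denote base change
to $k'$ by a prime. The map $s_i\mapsto[s_i]$ makes
$R'=\OO'[[x_2,\ldots,x_n]]$ a flat $R(s)$-algebra, and this extension
preserves lengths.

Fix generators of $V$ over $\OO$. For $\psi\in W'^\vee$ and $0\le i<e$
let $\beta_i(\psi)$ be the symmetric matrix of the form
$\psi(t^iB(\cdot,\cdot))$ with respect to these generators. On a dense
open subset $Y_0$ of $Y'$, each $\beta_i(\psi)$ has a constant Smith
normal form $\Delta_i$. Let $Z$ be the variety of all $(\psi,g,h)$, where
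$\psi\in Y_0$ and the $g_i,h_i$ are invertible matrices over
$\OO'/\pi^e$ with
\begin{equation}\label{smith}
\beta_i(\psi)\,g_i=h_i\,\Delta_i\qquad(0\le i<e).
\end{equation}
The fibers of $Z\to Y_0$ are non-empty and mutually isomorphic, say of
dimension $f$. The fiber over $\psi$ is open in the module of all
solutions $(g,h)$ of \eqref{smith}, so this module has length $f$.
Some component of $Z$ of dimension $\dim Y+f$ dominates $Y_0$. Since
$Y(k)$ is dense in $Y'$, this component contains a point $(\psi,g,h)$
with $\psi\in Y(k)$.

The linear part of \eqref{smith} at this point, in the unknowns
$(\delta,\dot g,\dot h)$, is
\[
\beta_i(\delta)\,g_i+\beta_i(\psi)\,\dot g_i=\dot h_i\,\Delta_i .
\]
Its solutions with $\delta=0$ form a module of length $f$. By
lemma~\ref{tangent}, $\dim Y$ is therefore at most the length of the
module of all $\delta$ which occur in a solution. Such a $\delta$
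satisfies
\[
\beta_i(\delta)=\dot h_ih_i^{-1}\beta_i(\psi)
-\beta_i(\psi)\,\dot g_ig_i^{-1}.
\]
So the form $\beta_i(\delta)$ vanishes on every pair of vectors from the
kernel of $\beta_i(\psi)$.

Let $A=\{x\in\La:\psi B(x,\La)=0\}$. This is an $R$-submodule of colength
$\rho$. The kernel of $\psi(t^iB(\cdot,\cdot))$ is $(A_{R'}:t^i)$. Hence
$\delta$ kills $t^i(A_{R'}:t^i)^2$ for every $i$. We conclude that
$\dim Y\le c\bigl((A_{R(s)})^\sharp\bigr)\le\vartheta\rho+\gamma$.
\end{proof}

The last lemma is Heath-Brown's argument \cite{HB} in the form in which
we need it.

\begin{lemma}\label{smooth}
Let $k$ be an infinite algebraic extension of $\F_p$, with $p$ odd. Let
$B:V\times V\to W$ be a $\vartheta$-tight pairing over $k$ with $V\ne0$
and $\vartheta<\frac12$.

Then there is $x\ne0$ with $B(x,x)=0$ and $B(x,V)=W$.
\end{lemma}
\begin{proof}
We may assume $W\ne0$. The pairing is defined over a finite field. We
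count points over larger and larger finite subfields $\F_q$ of $k$. Put
$d=\dim V-\dim W$.

Let $U\subset V$ be a rational subspace of codimension $a$. Let $\psi$ be
rational with $\rk_U\psi=\rho$, and let $A\subset U$ be the kernel of the
form $\psi\circ B$ on $U$. The tangent space at $\psi$ to the
determinantal scheme $\{\rk_U\le\rho\}$ is the annihilator of $A^2$. By
tightness its dimension is at most $\vartheta(a+\rho)$. The total degree
of the components of this scheme is bounded by B\'ezout's theorem. So
there are $O(q^{\vartheta(a+\rho)})$ such $\psi$, uniformly in $U$.
By \eqref{gauss}, $\#X(U)=O(q^{d-a+\vartheta a})$. For $U=V$ only
$\psi=0$ has rank zero, and we get $\#X(V)=q^d(1+o(1))$.

A zero $x$ with $B(x,V)\ne W$ lies in the kernel $U$ of $\psi\circ B$ for
some rational $\psi$ of rank $a\ge1$. The number of these zeros is thus
\[
O\Bigl(\sum_{a\ge1}q^{\vartheta a}\,q^{d-a+\vartheta a}\Bigr)=o(q^d).
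\]
So there are other zeros, and they are different from $0$.
\end{proof}

\section{Proofs of the theorems}
\subsection{Proof of theorem~\ref{thm3}.}
\begin{proof}
Let $n=\dim R$, and choose rational numbers
$r/M<\theta_0<\ldots<\theta_n<\theta$. By induction on $h$ we construct
$0\ne\La\subset R^M$ such that $\La_\p$ is $2^{\hgt\p}\theta_h$-tight
whenever $\hgt\p\le h$.

Let $K$ be the quotient field. Choose a subspace $V\subset K^M$ which
maximizes $\theta_0\dim V-\dim V^2$. The maximum is at least
$\theta_0M-r>0$, so $V\ne0$. By maximality $V$ is $\theta_0$-tight. Thus
$\La=V\cap R^M$ settles the case $h=0$.

Suppose that $\La$ has been found for $h-1$. Let $C$ be the cataproduct
of the localizations of $R$ at any sequence of primes $\p_\nu$ of height
$h$. By lemma~\ref{primes}, $C$ is regular over $R$. In particular its
non-maximal primes lie over primes of height $<h$. By lemmas
\ref{double} and \ref{regular}, $\La_C$ is $\theta_{h-1}$-good. So
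proposition~\ref{large} applies with $\theta'=2^h\theta_h$.

Call a prime $\p$ of height $h$ \emph{bad} if $\La_\p$ is not
$\theta'$-tight. We claim that there are only finitely many bad primes.
Otherwise take the $\p_\nu$ bad and pairwise distinct, and choose cofinite
submodules $A_\nu$ with $c(A_\nu^2)>\theta'c(A_\nu)$. By
proposition~\ref{large}, $\lim c(A_\nu)$ is finite. So \eqref{lim} shows
that $\La_C$ is not $\theta'$-tight. On the other hand, $\m_C\cap R$ lies
in almost all $\p_\nu$ and therefore has height $<h$. By lemmas
\ref{double} and \ref{regular}, $\La_C$ is $2^h\theta_{h-1}$-tight. This
contradiction proves the claim.

Let $\p$ be bad, and consider the function $\theta'c(A)-c(A^2)$ on the
cofinite submodules of $\La_\p$. By proposition~\ref{large} for the
constant sequence, it is non-negative for $c(A)>b$. For $c(A)\le b$ it is
at least $-c(\p^{2b}\La_\p^2)$. As $\theta'$ is rational, the function
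attains its minimum at some submodule $A(\p)$. By additivity of length,
the pairing $A(\p)$ is $\theta'$-tight.

Let $\La'$ be the intersection of $\La$ with the finitely many $A(\p)$.
Then $\La'_\p=A(\p)$ for bad $\p$, and $\La'_\p=\La_\p$ for all other
primes of height $\le h$. So $\La'$ has the required property for $h$.
\end{proof}

For the other two theorems we first reduce to power series rings. For
$n=0$ they follow from the dimension theorem, resp.\ from Chevalley's
theorem, so let $n\ge1$.

\begin{lemma}\label{reduce}
It suffices to treat $R=\OO[[x_2,\ldots,x_n]]$ and to find a non-trivial
zero in a ring $S$ with a regular local homomorphism $R\to S$. For
theorem~\ref{thm2} we require here that the residue field of $S$ is the
union of the extensions of $k$ of $l$-power degree.
\end{lemma}
\begin{proof}
Let $R$ and $S$ be as stated. By (P) there is a non-trivial zero in a
smooth $R$-algebra $T$ which maps to $S$, and we may assume that $T$ is a
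domain. The closed fiber of $T$ has a point over a field $k_1$, where
$k_1=k$, resp.\ $k_1/k$ is finite of $l$-power degree. Let $R_1$ be the
finite \'etale local extension of $R$ with residue field $k_1$. The
completion of $T\otimes_RR_1$ at the point is $R_1[[z_1,\ldots,z_d]]$. It
is flat over $T$, so it contains $T$. A non-zero power series over $R_1$
takes a non-zero value at suitable elements $z_i$ of the maximal ideal.
This gives a non-trivial zero in $R_1$.

Now let $R$ be arbitrary, and let the forms have coefficients in $R$. By
excellence $\hat R$ is reduced. Choose a minimal prime $\p$ with
$\dim\hat R/\p=n$, and let $L$ be the quotient field of $\hat R/\p$. By
Cohen's structure theorem, $\hat R/\p$ is finite over a subring
$P=\OO[[x_2,\ldots,x_n]]$ with the same residue field. We expand the forms
and the variables in a basis of $L$ over the quotient field of $P$. This
does not change the ratio of variables to forms. By the first part there
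is a non-trivial zero in $L\otimes_PP_1=L\otimes_RR_1$, where $P_1$ and
$R_1$ are the finite \'etale local extensions with a residue field $k_1$
as above. The field $L$ is a direct factor of the total quotient ring of
$\hat R$. Clearing denominators, we get a non-trivial zero in $\hat R_1$,
and by (P) one in $R_1$. Finally, $K\otimes_RR_1$ is a product of cyclic
extensions of $K$ whose degrees divide $[k_1:k]$.
\end{proof}

As $2$ is a unit, we may write the system as $B(x,x)=0$ with a symmetric
bilinear map $B:R^M\times R^M\to R^r$.

\subsection{Proof of theorem~\ref{thm1}.}
\begin{proof}
Let $R=\OO[[x_2,\ldots,x_n]]$. Since $M>2^nr$, there are numbers
$\theta>r/M$ and $\vartheta$ with $2^{n-1}\theta<\vartheta<\frac12$.
Let $\La$ be given by theorem~\ref{thm3}, and put $N=\La^2$. The standing
assumptions hold. Let $\gamma$ be the constant of
proposition~\ref{sharp}. As $\La$ has infinite length, there is a $j$
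such that $a=c(\m^j\La)$ satisfies $(1-2\vartheta)a>\gamma$.

For $e\ge j$ put
\[
V=\La/\m^e\La,\qquad U=\m^j\La/\m^e\La,\qquad W=N/\m^eN.
\]
The set $X(V)$ contains $0$ and is defined by $\ell(W)$ equations. Hence
\[
\dim X(V)\ge\ell(V)-\ell(W).
\]
On the other hand $\rk_V\psi\le\rk_U\psi+2a$. By proposition~\ref{ranks},
the set of all $\psi$ with $\rk_U\psi=\rho$ has dimension at most
$\vartheta(\rho+2a)+\gamma$. So lemma~\ref{dim} gives
\[
\dim X(U)\le\ell(V)-a-\ell(W)+2\vartheta a+\gamma<\ell(V)-\ell(W).
\]
Thus for every $e\ge j$ there is an element $v_e\in\La\setminus\m^j\La$
with $B(v_e,v_e)\in\m^eN$.

Let $C$ be the cataproduct of the constant sequence $R$. It is regular
over $R$ by lemma~\ref{primes}, and in particular $\La_C\subset C^M$. The
limit $v$ of the $v_e$ satisfies $B(v,v)=0$. Since $j$ does not depend on
$e$, we have $v\ne0$. Lemma~\ref{reduce} finishes the proof.
\end{proof}

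\subsection{Proof of theorem~\ref{thm2}.}
\begin{proof}
Let $R=\OO[[x_2,\ldots,x_n]]$. Let $(S,\m)$ be the ring of the same kind
whose residue field is the union of the extensions of $k$ of $l$-power
degree. By (A), $R\to S$ is regular. Since $M>2^{n+1}r$, there is
$\theta>r/M$ with $2^n\theta<\frac12$. Theorem~\ref{thm3} gives a
$2^n\theta$-tight submodule $0\ne\La\subset S^M$. Put $N=\La^2$.

We apply lemma~\ref{smooth} to $\La/\m\La$. By Nakayama's lemma we obtain
$v\in\La\setminus\m\La$ with $B(v,v)\in\m N$ and $B(v,\La)=N$. If
$B(v,v)\in\m^jN$ with $j\ge1$, choose $w\in\m^j\La$ with
$2B(v,w)=-B(v,v)$. Then $B(v+w,v+w)\in\m^{2j}N$ and $B(v+w,\La)=N$.
This process converges to a non-trivial zero in $S$, and
lemma~\ref{reduce} applies.
\end{proof}

\subsection{Proof of corollary~\ref{cor}.}
\begin{proof}
We follow Lang \cite{La} and Leep \cite{Le2}. We may assume that $F$ is
finite, of degree $d$, over $K(T_1,\ldots,T_m)$. In a basis, $r$ forms in
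$M$ variables become $rd$ forms in $Md$ variables. Let their coefficients
be polynomials of degree $\le a$ in each $T_i$. We look for a zero whose
coordinates are polynomials of degree $<D$ in each $T_i$. This amounts to
at most $rd(2D+a)^m$ quadratic equations in $MdD^m$ unknowns over $K$.
For large $D$, theorem~\ref{thm1} gives (1).

For (2) take $r=1$ and use theorem~\ref{thm2} with $l=3$. The form gets a
non-trivial zero in $F\otimes_KL$, where $L/K$ is cyclic of odd degree.
Hence it is isotropic over an extension of $F$ of odd degree. By
Springer's theorem \cite{Sp} it is isotropic over $F$.
\end{proof}

\section{An example}
None of the bounds on the number of variables can be lowered. Let $R$ be
regular, with regular parameters $x_1,\ldots,x_n$. Let $\phi_0$ be a
diagonal form over $R$ whose reduction is anisotropic. We can take
$\phi_0$ of dimension $1$ if the residue field is algebraically closed,
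and of dimension $2$ if it is finite. Over $F=K(T_1,\ldots,T_m)$ consider
\[
\phi=\phi_0\otimes\bigotimes_{i=1}^n\langle1,x_i\rangle
\otimes\bigotimes_{j=1}^m\langle1,T_j\rangle .
\]
Over a discrete valuation ring with uniformizer $\varpi$, a form
$\phi'\otimes\langle1,\varpi\rangle$ is anisotropic if the reduction of
$\phi'$ is. Applying this to $T_m,\ldots,T_1,x_n,\ldots,x_1$ in turn, we
see that $\phi$ is anisotropic. So $r$ copies of $\phi$ in disjoint sets
of variables have no non-trivial common zero. They involve $2^{n+m}r$,
resp.\ $2^{n+m+1}r$ variables. By Springer's theorem they acquire no zero
in extensions of odd degree either.

In particular, for odd $p$ and all $n\ge1$ the quotient fields of
$\Z_p[[x_2,\ldots,x_n]]$ and of $\F_p[[x_1,\ldots,x_n]]$ have
$u$-invariant exactly $2^{n+1}$.

\section{Appendix}
For $M>2^nr$, theorem~\ref{thm3} yields a pairing over the residue field
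which is $\vartheta$-tight with $\vartheta<1$. Theorem~\ref{thm1} would
therefore follow from Hensel's lemma alone if the following were true.

\begin{guess}
Over an algebraically closed field, lemma~\ref{smooth} holds for every
$\vartheta<1$.
\end{guess}

In fact the constant $\frac12$ cannot be raised.

\begin{example}
Let $E$ be a non-degenerate quadratic space of dimension $d=2m-1$ over an
algebraically closed field of characteristic $\ne2$. Let $V=E^m$, and let
$B(x,x)$ be the Gram matrix of $x=(x_1,\ldots,x_m)$, so that $W$ is the
space of symmetric $m\times m$ matrices. This pairing is
$\frac{m+1}{2m-1}$-tight, but $B(x,V)\ne W$ at every zero $x$.
\end{example}
\begin{proof}
The function $c(A^2)$ is upper semicontinuous on each Grassmannian of $V$
and invariant under $SO(E)\times GL_m$. So we may assume that $A$ is fixed
by a maximal torus. Then $A=\bigoplus_jA_j$ with subspaces $A_j\subset E$,
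say of codimension $c_j$. The $(i,j)$-th coordinate vector of $W$ lies in
$A^2$ unless $A_i\perp A_j$, and in that case $c_i+c_j\ge d$. Hence
\[
c(A^2)\le\sum_{i\le j}\frac{c_i+c_j}{d}=\frac{m+1}{d}\,c(A).
\]
At a zero, the $x_j$ span a totally isotropic subspace, which has
dimension at most $m-1$. So $\sum a_jx_j=0$ for some vector $a\ne0$, and
the linear form $w\mapsto a^{T}wa$ vanishes on $B(x,V)$.
\end{proof}

\end{document}
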